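\documentclass[12pt]{amsart}
\usepackage{fullpage,url}
\usepackage{amssymb}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{%
 {\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
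\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Tate-Shafarevich groups and quadratic twists]{Tate-Shafarevich groups and quadratic twists of arbitrary abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Corn used K3 surfaces to find nontrivial $2$-torsion in the Tate-Shafarevich groups of a density-zero family of quadratic twists of one genus-$2$ Jacobian. We prove that, for every nonzero abelian variety over every number field, each finite abelian $2$-group embeds in the Tate-Shafarevich groups of a positive proportion of the quadratic twists. In particular, the conjecture of Bhargava, Klagsbrun, Lemke Oliver and Shnidman on elements of given order holds whenever the order is a power of $2$. The elements are detected by a matrix of Fox derivatives instead of a Brauer-Manin obstruction.
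\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $k$, and let $A^\chi$ be its twist by a character $\chi \colon G_k \to \{\pm 1\}$. Descent by powers of $2$ gives the exact sequence
\begin{equation}\label{exact}
0 \to A^\chi(k) \otimes \Q_2/\Z_2 \to \Sel^{(2^\infty)}(k,A^\chi) \to \Sha(k,A^\chi)[2^\infty] \to 0.
\end{equation}
We ask how large the last group can be, and how often. It is the direct sum of a divisible group, conjecturally zero, and a finite group. We write $\Sha_{\rm nd}(k,A^\chi)$ for its quotient by the divisible part. Densities are taken with the characters ordered by the product of the norms of their ramified primes.

Following Logan and van Luijk \cite{lvl}, Corn \cite{corn} studied this question by means of Brauer-Manin obstructions on K3 surfaces. He proved that the curve
\[
C_N \colon y^2 = N(x^2-5x+1)(x^3-7x+10)(x+1)
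\]
has $\Sha(\Q,\Jac(C_N))[2] \ne 0$ whenever $N$ is a product of primes that split completely in a certain number field. Such $N$ have density zero. Bhargava, Klagsbrun, Lemke Oliver and Shnidman (\cite{bkls}, Conjecture 1.1) predict much more: for every $A \neq 0$, a positive proportion of the groups $\Sha(k,A^\chi)$ should contain an element of any given order. Our main theorem proves this for all powers of $2$, with no hypothesis on $A$ or $k$.

\begin{theorem}\label{main} Let $A$ be a nonzero abelian variety over a number field $k$. There is a constant $C>1$ with the following property. Let $n,r \ge 1$, and let $G$ be an abelian group that is killed by $2^n$ and generated by $r$ elements.
\begin{enumerate}
\item[(a)] The characters $\chi$ for which $G$ embeds in $\Sha_{\rm nd}(k,A^\chi)$, and hence in $\Sha(k,A^\chi)$, have lower density at least $\exp(-C^n r^2)$.
\item[(b)] If the $G_k$-module $A[2]$ is irreducible, the same is true of the characters for which $G$ is isomorphic to a direct summand of $\Sha(k,A^\chi)$.
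\end{enumerate}
One may also prescribe the restrictions of $\chi$ at finitely many places, at the cost of enlarging $C$. \end{theorem}

The exponent $r^2$ is best possible once $n$ is large enough in terms of $A$; see Proposition \ref{sharp}. For the curves above we obtain:

\begin{corollary} Every finite abelian $2$-group embeds in $\Sha(\Q,\Jac(C_N))$ for a positive proportion of the squarefree integers $N>0$. The same holds for $y^2=Nf(x)$, for any separable $f \in \Q[x]$ of degree at least $3$. \end{corollary}

The closest earlier work is that of Smith \cite{smith1,smith2}. He determines the distribution of the groups $\Sel^{(2^\infty)}(k,A^\chi)$, over what he calls the favored twists, under several conditions on the Galois module $A[4]$ (\cite{smith2}, Theorem 2.14). These conditions hold for generic odd-degree hyperelliptic Jacobians but already fail for some elliptic curves. Selmer coranks or $2$-Selmer groups in some excluded cases are treated in \cite{smith3} and \cite{bartelmorgan}. In another direction, Flynn \cite{flynn} found in each dimension an absolutely simple Jacobian over $\Q$ whose twists have unbounded $\Sha[2]$. Kim and Yu \cite{kimyu} recently proved unboundedness for all elliptic curves over number fields, and for certain abelian varieties with rational $2$-torsion. We know of no earlier proof that $\Sha(k,A^\chi)[2]$ is unbounded for arbitrary $A$.

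The strategy is to allow bounded errors throughout. In Section 2 we write down a matrix over $\Z_2$ that determines the Selmer group up to a bounded number of cyclic factors of each order. In Section 3 we show that, as some primes dividing the twist vary, the distribution of this matrix is nearly invariant under certain translations. Section 4 shows that these translations suffice to create many elementary divisors $2,4,\ldots,2^n$, and Section 5 counts the resulting twists.

Three ingredients are due to Smith: a bound for the moments of $2$-Selmer groups, valid for every $A$, which we quote as Theorem \ref{moments}; the use of an isogenous variety that depends on the twist; and the idea that an alternating sum over a cube of twists is governed by a symbol between two primes, to which a bilinear estimate applies. Presentations of Galois groups by inertia and Frobenius elements go back to Koch \cite{koch}, and Fox calculus was applied to class groups by Morishita \cite{morishita}.

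\section{A matrix for the Selmer group}

\subsection{Generalities} For a cofinitely generated $\Z_2$-module $U$ and $i \ge 1$, put $\nu_i(U) = \dim_{\F_2} (2^{i-1}U)[2]$. Then $\nu_i(U)-\nu_{i+1}(U)$ is the number of summands $\Z/2^i$ of $U$. By (\ref{exact}), this number is the same for $\Sel^{(2^\infty)}$, for $\Sha[2^\infty]$ and for $\Sha_{\rm nd}$. The invariant $\nu_1$ is subadditive in extensions and does not increase on passing to submodules or quotients. So an exact sequence $0 \to U' \to U \to U'' \to 0$ gives
\begin{equation}\label{ranks}
0 \le \nu_i(U)-\nu_i(U') \le \nu_1(U''), \qquad 0 \le \nu_i(U)-\nu_i(U'') \le \nu_1(U').
\end{equation}

For a square matrix $M$ over $\Z_2$, put $\nu_i(M) = \nu_i(\ker(M \otimes \Q_2/\Z_2))$. This is the number of elementary divisors of $M$, zeros included, that are divisible by $2^i$. In particular $\nu_1(M)$ is the corank of $M$ mod $2$. By (\ref{ranks}), deleting one row and one column changes $\nu_i(M)$ by at most $1$.

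\subsection{Generators and relations} Let $T$ be the $2$-adic Tate module of $A$, let $d=2\dim A$ be its rank, and let $\rho$ be the Galois action on it. Let $S$ be a finite set of places of $k$ containing the archimedean places, the places over $2$, and the places of bad reduction. Let $K/k$ be a finite Galois extension that contains $k(A[2])$ and is unramified outside $S$. Let $\Sigma \supseteq S$ be any finite set of places. In this section ``bounded'' means bounded in terms of $A$, $K$ and $S$, {\em independently of $\Sigma$}.

Let $K_\Sigma$ be the maximal pro-$2$ extension of $K$ unramified outside $\Sigma$, and put $\calG = \Gal(K_\Sigma/k)$. Both $\rho$ and all quadratic characters unramified outside $\Sigma$ factor through $\calG$. For each prime $p \in \Sigma \setminus S$ of $k$, fix a place of $K_\Sigma$ over $p$. The map $G_{k_p} \to \calG$ factors through the tame quotient, which has the profinite presentation
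\[
\langle \tau_p, \varphi_p \mid \varphi_p \tau_p \varphi_p^{-1} = \tau_p^{\Nm p} \rangle .
\]
Here $\tau_p$ generates inertia and $\varphi_p$ is a Frobenius element. We use the same names for their images in $\calG$.

Let $K'$ be the maximal elementary abelian $2$-extension of $K$ unramified outside $S$. Choose $\sigma_1,\ldots,\sigma_g \in \calG$ lifting the elements of the finite group $\Gal(K'/k)$; so $g$ is bounded. The $\sigma_i$ and the $\tau_p$ generate $\calG$ topologically. Indeed, it is enough to check this modulo the Frattini subgroup of the pro-$2$ group $\Gal(K_\Sigma/K)$. In that quotient, the kernel of the map to $\Gal(K'/k)$ is generated by the elements $\sigma_i\tau_p\sigma_i^{-1}$.

Let $F$ be the free profinite group on the symbols $\sigma_i$ and $\tau_p$, and fix a lift of each $\varphi_p$ to $F$, again written $\varphi_p$. Let $\Pi$ be the quotient of $F$ by the {\em local relators} $\varphi_p\tau_p\varphi_p^{-1}\tau_p^{-\Nm p}$, and put $R = \ker(\Pi \to \calG)$. The next lemma says that few relations are missing.

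\begin{lemma}\label{relations} For a finite $\F_2[\calG]$-module $U$, the dimension of $\Hom_\Pi(R,U)$ is at most a bounded multiple of $\dim U$. \end{lemma}

{\em Proof:} By left exactness we may suppose that $U$ is simple. The normal pro-$2$ subgroup $\Gal(K_\Sigma/K)$ then acts trivially, so there are only finitely many $U$ to consider. We use the exact sequence
\[
0 \to H^1(\calG,U) \to H^1(\Pi,U) \to \Hom_\Pi(R,U) \to H^2(\calG,U) \to H^2(\Pi,U).
\]
Let $G_\Sigma$ be the Galois group of the maximal extension of $k$ unramified outside $\Sigma$. The kernel of $G_\Sigma \to \calG$ has no quotient of order $2$. Hence $H^1(\calG,U) = H^1(G_\Sigma,U)$, and $H^2(\calG,U)$ injects into $H^2(G_\Sigma,U)$.

A cocycle $c$ on $\Pi$ is determined by its values on the generators, and the local relator at $p$ forces $c(\tau_p) \in U^{\varphi_p}$. So
\[
\dim H^1(\Pi,U) \le g \dim U + \sum_{p \in \Sigma \setminus S} \dim U^{\varphi_p}.
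\]
For $p \in \Sigma\setminus S$ we have $\dim H^1(k_p,U) - \dim H^0(k_p,U) = \dim U^{\varphi_p}$. The Greenberg-Wiles formula (\cite{nsw}, Theorem 8.7.9), with no local condition at $\Sigma$, therefore gives
\[
\dim H^1(G_\Sigma,U) \ge \sum_{p \in \Sigma \setminus S} \dim U^{\varphi_p} - O(1).
\]
Thus $H^1(\calG,U) \to H^1(\Pi,U)$ has bounded cokernel.

For $p \in \Sigma \setminus S$ the map $G_{k_p} \to \calG$ lifts to $\Pi$. So the kernel of $H^2(\calG,U) \to H^2(\Pi,U)$ consists of classes that are trivial at all these $p$, and a subgroup of bounded index in it is trivial at all of $\Sigma$. By Poitou-Tate duality (\cite{nsw}, Theorem 8.6.7), the group of classes in $H^2(G_\Sigma,U)$ trivial at $\Sigma$ is dual to the group of classes in $H^1(G_\Sigma,\Hom(U,\mu_2))$ trivial at $\Sigma$. The latter classes are unramified outside $S$, so their number is bounded. $\Box$

\subsection{The key comparison} For $q \in \Sigma \setminus S$, let $\partial_q \colon F \to \Z_2[[\calG]]$ be the Fox derivative with respect to $\tau_q$. This is the continuous cocycle that sends $\tau_q$ to $1$ and the other free generators to $0$. Put $\mu_{pq} = \partial_q(\varphi_p)$. If $c$ is a cocycle on $F$ with values in a discrete $2$-primary $\calG$-module, and $c$ vanishes on the $\sigma_i$, then
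\begin{equation}\label{fox}
c(\varphi_p) = \sum_q \mu_{pq}\, c(\tau_q).
\end{equation}
The elements $\mu_{pq}$ do not depend on any twist.

For a quadratic character $\chi$ of $\calG$, extend $\rho_\chi = \chi\rho$ to a continuous ring homomorphism $\Z_2[[\calG]] \to \End(T)$. Let $T_p = \{ y \in T : \rho(\varphi_p)y \equiv y \bmod 2T \}$. This is a lattice of rank $d$, equal to $T$ if $p$ splits completely in $K$.

\begin{definition} For $Q \subseteq \Sigma \setminus S$, let $M_Q(\chi) \colon \bigoplus_{q \in Q} T_q \to \bigoplus_{p \in Q} T$ be the map whose $(p,q)$ block is
\begin{equation}\label{blocks}
\rho_\chi(\mu_{pq}) \quad \text{if } p \ne q, \qquad\qquad \rho_\chi(\mu_{pp}) + \tfrac12(\rho_\chi(\varphi_p)-1) \quad \text{if } p=q.
\end{equation}
We regard it as a square matrix by fixing bases of $T$ and of the $T_p$, using the basis of $T$ whenever $T_p=T$. \end{definition}

\begin{remark}\label{signsonly} Since $\rho_\chi \equiv \rho$ mod $2$, the reduction of $M_Q(\chi)$ mod $2$ depends on $\chi$ only through the signs $\chi(\varphi_p)$, $p \in Q$. \end{remark}

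\begin{proposition}\label{compare} There is a constant $C_0$, depending only on $A$, $K$ and $S$, with the following property. If $\chi$ is a quadratic character of $\calG$ and $Q$ is the set of primes outside $S$ at which it ramifies, then
\[
\big| \nu_i(M_Q(\chi)) - \nu_i(\Sel^{(2^\infty)}(k,A^\chi)) \big| \le C_0 \quad \text{for all } i \ge 1.
\]
\end{proposition}

{\em Proof:} Put $V = T \otimes \Q_2$ and $W = V/T$, with $\calG$ acting by $\rho_\chi$; thus $W = A^\chi[2^\infty]$. Call a $W$-valued cocycle $c$ {\em admissible} if $c(\tau_p)=0$ for $p \in \Sigma\setminus(S \cup Q)$, and if for each $p \in Q$ some coboundary agrees with $c$ on $\tau_p$ and $\varphi_p$. Let $Z$ be the group of admissible cocycles on $\Pi$ that vanish on the $\sigma_i$.

We first identify $Z$ with the kernel of $M_Q(\chi)$ on $\bigoplus_{q \in Q} V/T_q$. Let $(y_q) \in V^Q$ represent an element of this kernel. Let $c$ be the cocycle on $F$ that sends $\tau_q$ to $y_q$ mod $T$ for $q \in Q$, and sends the other generators to $0$. For $p \in Q$ we have $\rho_\chi(\tau_p)=-1$. So by (\ref{fox}), the $p$th block row of equations says exactly that $c$ agrees on $\tau_p$ and $\varphi_p$ with the coboundary of $-y_p/2$. In particular $c$ kills the local relator at $p$. It also kills the local relator at each $p \notin Q$, because there $\tau_p$ acts trivially and $c(\tau_p)=0$. Hence $c \in Z$.

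Every element of $Z$ arises in this way: if it agrees at $p$ with the coboundary of $u_p$ mod $T$, take $y_p=-2u_p$. Moreover $c=0$ if and only if $y_p$ and $\frac12(\rho_\chi(\varphi_p)-1)y_p$ lie in $T$ for all $p \in Q$, that is, if and only if $y_p \in T_p$. This gives the identification.

Now let $Z_1$ be the group of admissible cocycles on $\calG$, and let $\Sel'$ be its image in $H^1(k,W)$. Then $\Sel'$ consists of the classes that are unramified outside $S \cup Q$ and trivial at $Q$. At a prime $p \notin S$ the Selmer condition is local triviality, since $A^\chi(k_p) \otimes \Q_2/\Z_2=0$. If also $p \notin Q$, this is the same as being unramified, since Frobenius has no eigenvalue $1$ on $V$. So we have maps
\[
Z \hookleftarrow Z \cap Z_1 \hookrightarrow Z_1 \twoheadrightarrow \Sel' \hookleftarrow \Sel^{(2^\infty)}(k,A^\chi).
\]
The cokernels of the three inclusions embed in $\Hom_\Pi(R,W)$, in $W^g$, and in $\bigoplus_{v \in S} H^1(k_v,W)$, respectively. The kernel of the surjection is a quotient of $W$. Each of these four groups has bounded $2$-torsion: for the first use Lemma \ref{relations}, and for the third note that $H^1(k_v,W)[2]$ is a quotient of $H^1(k_v,A[2])$. Now apply (\ref{ranks}). $\Box$

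\section{Varying the twist}

\subsection{The characters $\psi_p$}\label{characters} From now on we suppose that the ring of $S$-integers $\calO_{k,S}$ is a principal ideal domain. We also suppose that $K$ contains the ray class field of a modulus $\mathfrak m$, supported on $S$, such that every element congruent to $1$ mod $\mathfrak m$ is a square in $k_v$ for all $v \in S$. A prime $p \notin S$ is called {\em split} if it splits completely in $K$.

For each $p \notin S$ choose a generator $\pi_p$ of $p\calO_{k,S}$, with $\pi_p \equiv 1$ mod $\mathfrak m$ if $p$ is split. Let $\psi_p$ be the character of $k(\sqrt{\pi_p})$. Outside $S$ it is ramified exactly at $p$. If $p$ is split, then $\psi_p$ is trivial at the places of $S$, and Hilbert reciprocity gives
\begin{equation}\label{reciprocity}
\psi_p(\varphi_q) = \psi_q(\varphi_p) \qquad (q \notin S,\ q \ne p).
\end{equation}
For a squarefree ideal $\fd$ prime to $S$, put $\psi_\fd = \prod_{p \mid \fd} \psi_p$.

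Let $\calP(e)$ be the set of split primes with $2^{e-1} < \Nm p \le 2^e$. By the prime ideal theorem for $K$, we have $\#\calP(e) \asymp 2^e/e$ for large $e$.

\subsection{A bilinear estimate} The following lemma is of a standard type; compare Section 5 of \cite{smith1}. We view quadratic characters of a number field also as functions on its ideals.

\begin{lemma}\label{bilinear} Let $E$ be a number field of degree $D$. Let $\Psi_1,\ldots,\Psi_J \colon G_E \to \{\pm 1\}$ be distinct characters, whose conductors satisfy $|\disc E| \cdot \Nm\mathfrak f_i \le \Lambda$. Let $\calP$ be a set of primes of $E$ of norm at most $P$, where $P \ge 2$, and let $|\beta_i| \le 1$. Then
\[
\bigg( \sum_{\fp \in \calP} \Big| \sum_{i=1}^J \beta_i \Psi_i(\fp) \Big| \bigg)^2 \ll_D \#\calP \cdot \big( JP(\log P)^D + J^2\Lambda^3P^{1/2} \big).
\]
\end{lemma}

{\em Proof:} By Cauchy-Schwarz and positivity, the left side is
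\[
\ll \#\calP \sum_{i,i'} \Big| \sum_{\fa} \Psi_i(\fa)\Psi_{i'}(\fa) \exp(-\Nm\fa/P) \Big|,
\]
where $\fa$ runs over all nonzero integral ideals. For $i=i'$ the inner sum is $\ll P(\log P)^D$, since the number of ideals of given norm is bounded by the $D$-fold divisor function. For $i \ne i'$ it equals $\frac1{2\pi\sqrt{-1}}\int L(s)\Gamma(s)P^s\,ds$, where $L$ is the $L$-function of the nontrivial character $\Psi_i\Psi_{i'}$ without its Euler factors at $\mathfrak f_i\mathfrak f_{i'}$. Move the contour to $\mathrm{Re}\, s = 1/2$. There the primitive $L$-function is $\ll_D \Lambda(1+|s|)^{D}$ by the convexity bound \cite{rademacher}, and removing the Euler factors costs at most $\Lambda^2$. $\Box$

\subsection{The translations}\label{grid} Fix $n,m \ge 1$ and put $t=n+m$. Let $H$ be large, let $\Sigma$ consist of $S$ and all primes of norm at most $H$, and put
\[
Y_i = (\log H)^{(t+i)/4t} \qquad (1 \le i \le t).
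\]
Thus $(\log H)^{1/4} < Y_i \le (\log H)^{1/2}$ and $Y_i = o(Y_{i+1})$. Suppose we are given
\begin{itemize}
\item integers $e_i \in [Y_i,2Y_i]$, defining $X_i = \calP(e_i)$ and $X = X_1 \times \cdots \times X_t$;
\item a set $Q_0 \subseteq \Sigma \setminus S$ of at most $(\log\log H)^2$ primes, disjoint from the $X_i$;
\item a quadratic character $\chi_0$ of $\calG$.
\end{itemize}
For $x \in X$ put
\[
\chi_x = \chi_0\psi_{x_1}\cdots\psi_{x_t}, \qquad M(x) = M_{Q_0 \cup \{x_{n+1},\ldots,x_t\}}(\chi_x).
\]
The primes $x_1,\ldots,x_n$ index no rows or columns, so they affect $M(x)$ only through $\chi_x$. We call the coordinates belonging to $Q_0$ {\em passive}, and the $md$ coordinates belonging to $x_{n+1},\ldots,x_t$ {\em active}.

Let $\calB$ be the space of alternating matrices $B=(B_{ab})_{n<a,b\le t}$ over $\F_2$ with $B\one=0$, where $\one=(1,\ldots,1)$. For $B \in \calB$, let $\widehat B$ be the matrix of the same size as $M(x)$ that has an identity block in the active position $(a,b)$ when $B_{ab}=1$, and zeros elsewhere.

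\begin{proposition}\label{invariance} Let $0 \le j \le n$ and $B \in \calB$, and let $x$ be uniformly distributed in $X$. The distributions of $M(x)$ and of $M(x)+2^j\widehat B$ modulo $2^{j+1}$ differ by $o(1)$ in total variation as $H \to \infty$, uniformly in the $e_i$, $Q_0$ and $\chi_0$. \end{proposition}

{\em Proof:} Constants in this proof may depend on $A$, $K$, $S$, $n$ and $m$. Call a quantity {\em negligible} if it is $O(\exp(-c(\log H)^{1/4}))$ for some constant $c>0$. For example, $1/\#X_i$ is negligible.

\smallskip

{\bf Step 1: Fourier coefficients.} There are only $\exp(O((\log\log H)^4))$ matrices of the relevant size over $\Z/2^{j+1}$. By Fourier inversion, it is enough to show that $\avg_x \xi(M(x))$ is negligible for each additive character $\xi$ of this group of matrices with $\xi(2^j\widehat B) \ne 1$.

For active positions $a,b$, define a linear form $\xi_{ab} \colon \End(T/2T) \to \F_2$ by letting $(-1)^{\xi_{ab}(y)}$ be the value of $\xi$ on the matrix whose only nonzero block is $2^jy$, in position $(a,b)$. Put $\lambda_a = \xi_{aa}(1)$ if $j=0$, and $\lambda_a=0$ otherwise. There are $a>b$ with
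\begin{equation}\label{pair}
\xi_{ab}(1)+\xi_{ba}(1)+\lambda_a+\lambda_b = 1.
\end{equation}
Indeed, sum the left side over the pairs $a>b$ with $B_{ab}=1$. The $\lambda$'s cancel because $B\one=0$, and what remains is $1$ because $\xi(2^j\widehat B) \neq 1$. We fix all coordinates of $x$ except $x_1,\ldots,x_j$, $p=x_a$ and $q=x_b$.

\smallskip

{\bf Step 2: Cubes.} Split the average into $4^j$ parts according to the signs $\psi_{x_i}(\varphi_p)$ and $\psi_{x_i}(\varphi_q)$ for $i \le j$. Let $f$ be $\xi(M(x))$ times the indicator function of one part. For $\ell,\ell' \in X_1 \times \cdots \times X_j$ and $\omega \in \{0,1\}^j$, let $\ell^\omega$ have $i$th entry $\ell_i$ if $\omega_i=0$ and $\ell_i'$ if $\omega_i=1$. Write
\[
\Delta M = \sum_\omega (-1)^{|\omega|} M(\ell^\omega,p,q).
\]
Applying Cauchy-Schwarz once in each of the first $j$ variables gives
\begin{equation}\label{box}
|\avg f|^{2^j} \le \avg_{\ell,\ell'} \bigg| \frac1{\#X_a \#X_b} \sum_{p \in X_a'} \sum_{q \in X_b'} \xi(\Delta M) \bigg|.
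\end{equation}
Here $X_a'$ is the set of $p \in X_a$ at which $\psi_{\ell_i}$ and $\psi_{\ell_i'}$ both take the chosen sign for all $i \le j$, and similarly for $X_b'$. When $j=0$ we have $\Delta M=M$, and (\ref{box}) is trivial.

The terms with $\ell_i=\ell_i'$ for some $i$ contribute negligibly, so fix $\ell,\ell'$ with $\ell_i \ne \ell_i'$ for all $i$. Let $E$ be the extension of $K$ cut out by the $j$ characters $\psi_{\ell_i}\psi_{\ell_i'}$, and let $\Gamma = \Gal(E/k)$. The primes in $X_a'$ and $X_b'$ split completely in $E$. Let $\Theta \colon \Gamma \to \{0,1\}$ be the indicator function of the set on which all $j$ characters equal $-1$. Then $\Theta(\gamma^{-1})=\Theta(\gamma)$. The image $\gamma_0 \in \Gamma$ of $\tau_{\ell_1}\cdots\tau_{\ell_j}$ has $\Theta(\gamma_0)=1$ and $\bar\rho(\gamma_0)=1$, where $\bar\rho$ is $\rho$ mod $2$.

\smallskip

{\bf Step 3: The blocks of $\Delta M$.} For functions of $(p,q)$ of absolute value $1$, write $f_1 \sim f_2$ if $f_1/f_2$ has the form $\alpha(p)\beta(q)$ with $|\alpha|=|\beta|=1$. For $\sigma \in \calG$ we have
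\begin{equation}\label{cube}
\sum_\omega (-1)^{|\omega|} \chi_{(\ell^\omega,p,q)}(\sigma) = 2^j\,\Theta(\sigma)\,\chi_{(\ell,p,q)}(\sigma).
\end{equation}
Write $\sum_\gamma \bar\mu_{uv}(\gamma)\gamma$ for the image of $\mu_{uv}$ in $\F_2[\Gamma]$. By (\ref{cube}), the term $\rho_\chi(\mu_{uv})$ of (\ref{blocks}) contributes
\[
2^j \sum_{\gamma \in \Gamma} \bar\mu_{uv}(\gamma)\Theta(\gamma)\bar\rho(\gamma) \pmod{2^{j+1}}
\]
to the $(u,v)$ block of $\Delta M$. The twisting character has disappeared. So unless $\{u,v\}=\{p,q\}$, this contribution depends on at most one of $p$ and $q$.

Next consider the term $\frac12(\rho_\chi(\varphi_u)-1)$. If $u \ne p,q$, it contributes a constant plus $2^{j-1}\psi_p(\varphi_u)\psi_q(\varphi_u)y$, with $y \in \End(T)$ independent of $p$ and $q$. Since $(\psi_p-1)(\psi_q-1) \equiv 0$ mod $4$, this is a function of $p$ plus a function of $q$ modulo $2^{j+1}$. If $u=p$ and $j \ge 1$, it contributes $0$, since $\Theta(\varphi_p)=0$. If $u=p$ and $j=0$, it depends on $q$ only through $\psi_q(\varphi_p)$, and changing that sign adds the identity mod $2$. The case $u=q$ is symmetric. Altogether,
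\begin{equation}\label{topterm}
\xi(\Delta M) \sim \psi_q(\varphi_p)^{\lambda_a}\psi_p(\varphi_q)^{\lambda_b} \prod_{\Theta(\gamma)=1} (-1)^{\bar\mu_{pq}(\gamma)\xi_{ab}(\bar\rho(\gamma)) + \bar\mu_{qp}(\gamma)\xi_{ba}(\bar\rho(\gamma))}.
\end{equation}

\smallskip

{\bf Step 4: Fox derivatives as quadratic residue symbols.} Let $\bar\partial_u \colon F \to \F_2[\Gamma]$ be the reduction of $\partial_u$, and let $U$ be the span of the $\bar\partial_u$ with $u \in X_a' \cup X_b'$. Let $S'$ consist of $S$ and the $2j$ primes $\ell_i,\ell_i'$. Let $U_0 \subseteq U$ be the subspace of cocycles that factor through $\calG$ and whose classes are trivial at all places of $S'$.

The index of $U_0$ in $U$ is $O(1)$. To see this, note that $\bar\partial_u$ kills the local relator at every prime $v \notin S'$. For $v \ne u$ this holds because $\tau_v$ acts trivially and $\bar\partial_u(\tau_v)=0$. For $v=u$ it holds because $\tau_u$ and $\varphi_u$ both act trivially and $\Nm u$ is odd. The other $2j$ local relators impose $O(1)$ linear conditions. So does vanishing on $R$, by Lemma \ref{relations}, and so does triviality at $S'$.

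Partition $X_a'$ and $X_b'$ into $O(1)$ classes according to the coset $\bar\partial_u+U_0$. We restrict $p$ and $q$ to one class each, and fix members $p_0$ and $q_0$ of these classes. Let $\fp,\fq,\fp_0,\fq_0$ be the primes of $E$ below the chosen places of $K_\Sigma$.

The cocycle $c=\bar\partial_q+\bar\partial_{q_0}$ lies in $U_0$. It restricts to a $\Gamma$-equivariant homomorphism $G_E \to \F_2[\Gamma]$. Its coefficient at $1 \in \Gamma$, written multiplicatively, is a quadratic character $\eta_q$ of $G_E$, and its coefficient at $\gamma$ is the conjugate character $\fa \mapsto \eta_q(\gamma^{-1}\fa)$. The character $\eta_q$ is trivial at the places over $S'$. Evaluating $c$ on the $\tau_v$ shows that $\eta_q$ is ramified exactly at $\fq$ and $\fq_0$ if $q \ne q_0$, while $\eta_{q_0}=1$. Define $\eta_p$ in the same way from $\bar\partial_p+\bar\partial_{p_0}$. Evaluating the two cocycles on $\varphi_p$ and $\varphi_q$ gives
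\[
(-1)^{\bar\mu_{pq}(\gamma)+\bar\mu_{pq_0}(\gamma)} = \eta_q(\gamma^{-1}\fp), \qquad (-1)^{\bar\mu_{qp}(\gamma^{-1})+\bar\mu_{qp_0}(\gamma^{-1})} = \eta_p(\gamma\fq).
\]
Hilbert reciprocity in $E$, applied to $\eta_q$ and $\fa \mapsto \eta_p(\gamma\fa)$, gives
\[
\eta_q(\gamma^{-1}\fp)\,\eta_q(\gamma^{-1}\fp_0) = \eta_p(\gamma\fq)\,\eta_p(\gamma\fq_0).
\]
Therefore
\begin{equation}\label{symbols}
(-1)^{\bar\mu_{pq}(\gamma)} \sim \eta_q(\gamma^{-1}\fp) \sim \eta_p(\gamma\fq) \sim (-1)^{\bar\mu_{qp}(\gamma^{-1})}.
\end{equation}
When $j=0$, the augmentation of $c$ is a quadratic character of $G_k$ that is trivial at $S$ and has the same ramification as $\psi_q\psi_{q_0}$. Since $\calO_{k,S}$ has class number one, it equals $\psi_q\psi_{q_0}$. The same argument applies to $p$, so for $j=0$ we have
\begin{equation}\label{legendre}
\psi_q(\varphi_p) \sim \prod_{\gamma \in \Gamma} \eta_q(\gamma^{-1}\fp) \sim \psi_p(\varphi_q).
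\end{equation}

\smallskip

{\bf Step 5: Cancellation.} Substituting (\ref{symbols}) and (\ref{legendre}) in (\ref{topterm}), we find $\xi(\Delta M) \sim \Psi_q(\fp)$, where
\[
\Psi_q(\fa) = \prod_{\gamma \in \Gamma} \eta_q(\gamma^{-1}\fa)^{w(\gamma)}, \qquad w(\gamma) = \Theta(\gamma)\big(\xi_{ab}(\bar\rho(\gamma))+\xi_{ba}(\bar\rho(\gamma^{-1}))\big)+\lambda_a+\lambda_b .
\]
By (\ref{pair}), $w(\gamma_0)=1$. So $\Psi_q$ is ramified at $\gamma_0\fq$ for $q \ne q_0$. As it is ramified only over $q$ and $q_0$, the characters $\Psi_q$ are distinct.

Apply Lemma \ref{bilinear} with $P=2^{e_a}$. The field $E$ has degree $O(1)$, and $E/K$ is ramified only over the $\ell_i$ and $\ell_i'$. Since $j<b<a$, we may take $\log\Lambda \ll e_b$, so that $\Lambda=P^{o(1)}$. Hence the contribution of our two classes to the inner expression in (\ref{box}) has squared absolute value
\[
\ll \frac{P}{\#X_a}\left( \frac{(\log P)^{O(1)}}{\#X_b} + P^{-1/2+o(1)} \right).
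\]
This is negligible, because $P/\#X_a \ll \log P \le \log H$. $\Box$

\section{An algorithm for the elementary divisors}

\subsection{Frames} Consider square matrices $M$ over $\Z_2$ with $md$ active coordinates, arranged in $m$ blocks of size $d$ as above, and any number of passive coordinates. Let $M^0$ be the submatrix of passive rows and columns. To treat left and right kernels together, put $\widetilde M = M \oplus M^{\mathsf T}$. It acts on pairs of vectors $z=(v,w)$.

For $1 \le \alpha \le d$, let $v^\alpha \in \F_2^m$ list the $\alpha$th coordinates mod $2$ of the $m$ active blocks of $v$. We call these vectors the {\em components} of $v$. A pair $z$ thus has $2d$ components, which we write $z^\alpha$. For $B \in \calB$, the matrix $\widehat B$ is symmetric, the vector $\widehat Bv$ has zero passive part, and $(\widehat Bv)^\alpha = Bv^\alpha$.

\begin{definition} A {\em frame} for $M$ of level $j \ge 0$ and size $s$ is a sequence of pairs $z_1,\ldots,z_s$ with $\widetilde Mz_i \equiv 0$ mod $2^j$, such that $\one$ and the $2ds$ components $z_i^\alpha$ are linearly independent in $\F_2^m$. \end{definition}

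\begin{lemma}\label{step} Let $j,b_0,s' \ge 0$ and $r \ge 1$. Suppose that $\nu_1(M^0) \le b_0$ and that $M$ has a frame of level $j$ and size $2b_0+11d^2(s'+r)$. Then there is a $B \in \calB$ such that $M+2^j\widehat B$ has a frame of level $j+1$ and size $s'$ and, if $j \ge 1$, has at least $r$ elementary divisors equal to $2^j$. \end{lemma}

{\em Proof:} When $\widetilde Mz \equiv 0$ mod $2^j$, put $\theta(z) = 2^{-j}\widetilde Mz$ mod $2$. This is linear in $z$. Integer combinations of the members of a frame form another frame, provided that their coefficient vectors are independent mod $2$. We shrink the frame twice in this way and then construct $B$.

\smallskip

(1) The passive submatrix of $\widetilde M$ has corank at most $2b_0$ mod $2$. So we can pass to a frame of size $11d^2(s'+r)$ for which the passive part of each $\theta(z_i)$ lies in the image of that submatrix mod $2$. Subtract from each $z_i$ a suitable multiple of $2^j$ supported on the passive coordinates. This leaves its components unchanged and makes the passive part of $\theta(z_i)$ zero.

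\smallskip

(2) On the $\F_2$-space of coefficient vectors for this frame we have $2d$ linear forms $\one\cdot\theta(z)^\beta$ and $4d^2$ bilinear forms $z^\alpha\cdot\theta(z')^\beta$. We construct a subspace of dimension $s'+r$ on which they all vanish identically, one basis vector at a time. After $i<s'+r$ vectors have been chosen, the next must satisfy $2d+8d^2i$ linear equations and $4d^2$ quadratic equations. Another $i$ linear equations place it in a complement of the span of its predecessors. These equations are homogeneous, and their degrees sum to less than $11d^2(i+1)$. So the Chevalley-Warning theorem provides a nonzero solution. We obtain a frame $z_1,\ldots,z_{r+s'}$ on whose span all the forms vanish.

\smallskip

(3) Let $Z \subseteq \F_2^m$ be the span of $\one$ and the components of this frame. Define a linear map $f \colon Z \to \F_2^m$ by $f(\one)=0$ and $f(z_i^\alpha)=\theta(z_i)^\alpha$. By (2), its image is orthogonal to $Z$. Choose a projection $\pi$ of $\F_2^m$ onto $Z$ and put $B_0 = f\pi+(f\pi)^{\mathsf T}$. This matrix is alternating. It agrees with $f$ on $Z$, because $(f\pi)^{\mathsf T}$ kills $Z$. Hence $B_0 \in \calB$, and $z_1,\ldots,z_{r+s'}$ is a frame of level $j+1$ for $M+2^j\widehat B_0$. If $j=0$ we are done.

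\smallskip

(4) Suppose that $j \ge 1$, and write $z_i=(v_i,w_i)$. Extend $\one$ and the components of the frame to a basis of $\F_2^m$. Let $B_1 \in \calB$ be the matrix of the alternating form that pairs $v_i^1$ with $w_i^1$ for $1 \le i \le r$ and vanishes on all other pairs of basis vectors. Put $B=B_0+B_1$ and $M'=M+2^j\widehat B$. Since $B_1$ kills the components of $z_{r+1},\ldots,z_{r+s'}$, these pairs form a frame of level $j+1$ for $M'$. For $i,i' \le r$ we have
\[
M'v_i \equiv 0, \quad w_i^{\mathsf T}M' \equiv 0 \pmod{2^j}, \qquad\quad w_i^{\mathsf T}M'v_{i'} \equiv 2^j\delta_{ii'} \pmod{2^{j+1}}.
\]
Change bases so that $M'$ is in Smith normal form. At a diagonal entry $2^h$ with $h<j$, the coordinates of $v_{i'}$ and $w_i$ are divisible by $2^{j-h}$, so the contribution to $w_i^{\mathsf T}M'v_{i'}$ is divisible by $2^{2j-h}$. Thus only the entries equal to $2^j$ contribute mod $2^{j+1}$. The identity matrix of size $r$ over $\F_2$ is therefore a sum of matrices of rank at most one, indexed by these entries. So there are at least $r$ of them. $\Box$

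\subsection{Iteration} Given $n,r \ge 1$ and $b_0 \ge 0$, define
\begin{equation}\label{sizes}
s_{n+1}=0, \qquad s_j = 2b_0+11d^2(s_{j+1}+r) \quad (0 \le j \le n), \qquad m=2ds_0+1.
\end{equation}

\begin{proposition}\label{iterate} Take this value of $m$ in \S\ref{grid}. The probability that $M(x)$ has at least $r$ elementary divisors equal to $2^i$ for each $1 \le i \le n$ is at least
\[
2^{-(n+1)m^2} \Pr\big( \nu_1(M_{Q_0}(\chi_x)) \le b_0 \big) - o(1),
\]
uniformly in the $e_i$, $Q_0$ and $\chi_0$. \end{proposition}

{\em Proof:} Let $\calW_j$ be the set of matrices $M$ with $\nu_1(M^0) \le b_0$ that have a frame of level $j$ and size $s_j$, and have at least $r$ elementary divisors equal to $2^i$ for each $1 \le i<j$. For $j \ge 1$, membership in $\calW_j$ depends only on $M$ mod $2^j$. Frames of level $0$ and size $s_0$ exist by the choice of $m$, so $\calW_0$ is defined by the condition $\nu_1(M^0) \le b_0$ alone.

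Adding $2^j\widehat B$ changes neither $M^0$ nor $M$ mod $2^j$. So by Lemma \ref{step}, each $M \in \calW_j$ has a translate $M+2^j\widehat B$ in $\calW_{j+1}$. By Proposition \ref{invariance},
\[
\Pr(M(x) \in \calW_j) \le \sum_{B \in \calB} \Pr(M(x)+2^j\widehat B \in \calW_{j+1}) \le 2^{m^2}\Pr(M(x) \in \calW_{j+1})+o(1).
\]
Apply this for $j=0,\ldots,n$. $\Box$

\section{Proof of the main theorem}

Let $S_0$ be the finite set of places at which the restriction of $\chi$ is prescribed. By weak approximation, some global character has the prescribed restrictions. Twisting $A$ by it, we may suppose that they are all trivial. Choose $S \supseteq S_0$ as in Sections 2 and 3, so large that $\calO_{k,S}^*$ surjects onto $\prod_{v \in S_0} k_v^*/(k_v^*)^2$. We can then take every $\pi_p$ to be a square at the places of $S_0$.

Let $\calX(H)$ be the set of quadratic characters for which the product of the ramified primes outside $S$ has norm at most $H$. These are the products of a character unramified outside $S$ and a character $\psi_\fd$ with $\Nm\fd \le H$, so $\#\calX(H) \asymp H$. Ignoring the primes of $S$, or multiplying by a fixed character, changes heights by a bounded factor. It therefore changes upper and lower densities by a bounded factor, which is harmless.

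We use the following special case of a theorem of Smith.

\begin{theorem}\label{moments} (\cite{smith2}, Theorem 2.6) Let $A'$ be an abelian variety over $k$ with good reduction outside $S$. Write $\mathcal T(A',\chi) = \prod_p \#A'(k_p)[2]$, the product being over the primes $p \notin S$ at which $\chi$ ramifies. There is a constant $C'$ such that, for each integer $\kappa \ge 1$ and all $H$ sufficiently large in terms of $\kappa$,
\[
\avg_{\chi \in \calX(H)} \left( \frac{\#\Sel^{(2)}(k,(A')^\chi)\cdot \mathcal T(A',\chi)}{\max_U \mathcal T(A'/U,\chi)} \right)^{\kappa} \le \exp(C'\kappa^2),
\]
where $U$ runs over the $G_k$-submodules of $A'[2]$. \end{theorem}

We apply it as in \cite{smith2}, Remark 2.8. As $A'$ runs over the varieties $k$-isogenous to $A$, the modules $A'[2]$ fall into finitely many isomorphism classes, by the Hermite-Minkowski theorem. Let $\calA$ be a finite set of such varieties representing all the classes. If $A[2]$ is irreducible there is just one class, by the Brauer-Nesbitt theorem, and we take $\calA=\{A\}$. For each $\chi$, some $A' \in \calA$ maximizes $\mathcal T(A',\chi)$ over the whole isogeny class. Hence there is a constant $C_1$ such that, for each $\kappa \geq 1$ and all large $H$,
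\begin{equation}\label{minmoment}
\avg_{\chi \in \calX(H)} \ \min_{A' \in \calA} \big(\#\Sel^{(2)}(k,(A')^\chi)\big)^\kappa \le \exp(C_1\kappa^2).
\end{equation}
Choose $K$ as in \S\ref{characters}, containing $k(A'[2])$ for all $A' \in \calA$. The preceding sections then apply to every $A' \in \calA$, and we let $C_0$ be an integer that serves for all of them in Proposition \ref{compare}.

In (\ref{sizes}) the number $m$ depends on $b_0$. So we need a bound $b_0$ for the corank of the passive submatrix that does not depend on $m$. The next lemma will let us transfer such a bound from (\ref{minmoment}).

\begin{lemma}\label{signs} Put $\delta = 1/(30[K:k])$. Let $e$ run over the integers with $H^{1/2} \le 2^e \le H$, and let $\fe$ run over the squarefree ideals prime to $S$ with $1<\Nm\fe \le H^\delta$. Then
\[
\sum_e \sum_\fe \frac1{\Nm\fe} \Big| \avg_{p \in \calP(e)} \prod_{q \mid \fe} \psi_p(\varphi_q) \Big| = o(1).
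\]
\end{lemma}

{\em Proof:} It is enough to bound the sum over $\fe$ by $O((\log H)^{-2})$ for each $e$. By (\ref{reciprocity}), the inner average is the average of $\psi_\fe|_{G_K}$ over the primes of $K$ above $\calP(e)$. The characters $\psi_\fe|_{G_K}$ are distinct and nontrivial, and their conductors have norm $\ll (\Nm\fe)^{[K:k]} \le H^{1/30}$.

Put $D=[K:\Q]$. There are $O(Y)$ ideals with $Y<\Nm\fe \le 2Y$. By Lemma \ref{bilinear}, with the $\beta_i$ equal to the signs of the averages, they contribute
\[
\ll Y^{-1/2}(\log H)^{D+1}+H^{-1/20}.
\]
Summing dyadically disposes of all $\fe$ with $\Nm\fe>(\log H)^{2D+6}$.

The remaining terms are covered by the Siegel-Walfisz theorem for the fixed field $K$ (\cite{mitsui}; see also \cite{goldstein}). It states that, for any fixed $c,c'>0$, we have $\sum_{\Nm\fp \le P}\Psi(\fp) \ll P(\log P)^{-c}$ uniformly over the nontrivial ray class characters $\Psi$ of $K$ whose conductor has norm at most $(\log P)^{c'}$. $\Box$

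\begin{proposition}\label{count} There is a constant $C_2>1$ such that the following holds for all $n,r \ge 1$ and all $H$ sufficiently large in terms of $n$ and $r$. At least $\exp(-C_2^nr^2)H$ characters $\chi \in \calX(H)$ are trivial at $S_0$ and have the property that
\[
(\Z/2 \times \Z/4 \times \cdots \times \Z/2^n)^r
\]
is a direct summand of $\Sha_{\rm nd}(k,(A')^\chi)$ for some $A' \in \calA$. \end{proposition}

{\em Proof:} Let $m \geq 1$ be arbitrary for the moment, and take $t$, $Y_i$ and $\Sigma$ as in \S\ref{grid}. In this proof, implied constants depend only on $\calA$, $K$ and $S$. The terms $o(1)$, and the threshold for $H$, may also depend on $n$ and $m$.

\smallskip

{\bf Step 1: Two random twists.} Let $I_i$ be the set of integers in $[Y_i,(1+1/t)Y_i]$. Call a prime {\em reserved} if it lies in $\calP(e)$ for some $e \in I_1 \cup \cdots \cup I_t$. The sum of $1/\Nm p$ over the reserved primes is $\ll \sum_i \#I_i/Y_i \ll 1$. Let $\calD$ be the set of squarefree ideals of norm at most $H^\delta$ that are prime to $S$ and to the reserved primes. Then
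\[
L := \sum_{\fd \in \calD} \frac1{\Nm\fd} \gg \log H \prod_{p \text{ reserved}} \Big(1+\frac1{\Nm p}\Big)^{-1} \gg \log H.
\]

Choose $\fd \in \calD$ with probability $1/(L\,\Nm\fd)$, and let $Q_0$ be its set of prime factors. Since $\calD$ is closed under taking divisors,
\begin{equation}\label{divides}
\Pr(\fe \mid \fd) \le 1/\Nm\fe \quad \text{for every ideal } \fe.
\end{equation}
So the mean of $\#Q_0$ is $O(\log\log H)$, and $\#Q_0 \le (\log\log H)^2$ with probability $1-o(1)$.

Next choose each $e_i \in I_i$ uniformly and independently. Let $e_*$ and $e'$ be the largest integers with
\[
2^{e_*+e_1+\cdots+e_t}\,\Nm\fd \le H, \qquad 2^{e'}\,\Nm\fd \le H.
\]
Both $2^{e_*}$ and $2^{e'}$ lie in $[H^{1/2},H]$. Finally choose $x_i \in \calP(e_i)$, $p_* \in \calP(e_*)$ and $p' \in \calP(e')$ uniformly and independently, and put
\[
\chi = \psi_\fd\psi_{p_*}\psi_{x_1}\cdots\psi_{x_t}, \qquad \chi'=\psi_\fd\psi_{p'}.
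\]
Both characters lie in $\calX(H)$ and are trivial at $S_0$. The character $\chi$ determines $\fd$, $p_*$ and the $x_i$, since the $x_i$ are its reserved ramified primes and $p_*$ is its largest ramified prime. So for a constant $C_3$, any given value of $\chi$ has probability at most
\begin{equation}\label{mass}
\frac1{L\,\Nm\fd}\cdot\frac1{\#\calP(e_*)}\cdot\prod_{i=1}^t \frac1{\#I_i\,\#\calP(e_i)} \le \frac{(C_3t)^t}{H}.
\end{equation}
In the same way, any given value of $\chi'$ has probability $\ll 1/H$.

\smallskip

{\bf Step 2: The passive submatrix.} By the last bound and (\ref{minmoment}) with $\kappa=1$, the mean of $\min_{A'} \#\Sel^{(2)}(k,(A')^{\chi'})$ is $O(1)$. The $2$-Selmer group surjects onto the $2$-torsion of the $2^\infty$-Selmer group. Apply Markov's inequality and Proposition \ref{compare}, and delete the rows and columns of $p'$. We obtain a constant $b_0$, independent of $n$ and $m$, such that with probability at least $3/4$,
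\begin{equation}\label{passive}
\nu_1(M_{Q_0}(\chi')) \le b_0 \quad \text{for the matrix attached to some } A' \in \calA.
\end{equation}

Condition on $\fd$, the $e_i$ and the $x_i$. The sign vectors $(\chi(\varphi_q))_{q \in Q_0}$ and $(\chi'(\varphi_q))_{q \in Q_0}$ are then fixed translates of $(\psi_{p_*}(\varphi_q))_{q}$ and $(\psi_{p'}(\varphi_q))_{q}$. In total variation, the distance of either one from the uniform distribution on $\{\pm1\}^{Q_0}$ is at most the sum of the absolute values of its nontrivial Fourier coefficients. This is at most
\[
\sum_{H^{1/2} \le 2^e \le H} \ \sum_{1 \ne \fe \mid \fd} \Big| \avg_{p \in \calP(e)} \prod_{q \mid \fe}\psi_p(\varphi_q) \Big|,
\]
which has mean $o(1)$ by (\ref{divides}) and Lemma \ref{signs}. By Remark \ref{signsonly}, (\ref{passive}) therefore holds with $\chi$ in place of $\chi'$ with probability at least $3/4-o(1)$. So we may fix $A' \in \calA$, possibly depending on $H$, for which
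\[
\Pr\big(\nu_1(M_{Q_0}(\chi)) \le b_0\big) \ge \frac1{2\#\calA}.
\]

\smallskip

{\bf Step 3: Counting.} Put $r'=r+2C_0+2(n+1)d$, and now define $m$ by (\ref{sizes}) with $r'$ in place of $r$. Then $t=n+m \le C_4^nr$ for a constant $C_4$. Condition on $\fd$, the $e_i$ and $p_*$, apply Proposition \ref{iterate} to $A'$ with $\chi_0=\psi_\fd\psi_{p_*}$, and average. For large $H$, with probability at least $2^{-(n+1)m^2}/(4\#\calA)$, the matrix $M(x)$ has at least $r'$ elementary divisors equal to $2^i$ for each $1 \le i \le n$.

The matrix $M(x)$ is obtained from the matrix of Proposition \ref{compare} by deleting the rows and columns of the $n+1$ primes $p_*,x_1,\ldots,x_n$. So each of its invariants $\nu_i$ is within $C_0+(n+1)d$ of that of $\Sel^{(2^\infty)}(k,(A')^\chi)$. In the event just described, this Selmer group, and hence $\Sha_{\rm nd}(k,(A')^\chi)$, has at least $r$ summands $\Z/2^i$ for each $1 \le i \le n$. By (\ref{mass}), the number of characters obtained is at least
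\[
\frac{2^{-(n+1)m^2}}{4\#\calA\,(C_3t)^t}\,H \ge \exp(-C_2^nr^2)H
\]
for a suitable $C_2$. $\Box$

\smallskip

{\em Proof of Theorem \ref{main}:} If $A[2]$ is irreducible, then $\calA=\{A\}$ and (b) follows directly from Proposition \ref{count}.

For (a), choose for each $A' \in \calA$ a pair of isogenies $A' \to A$ and $A \to A'$ whose composites are multiplication by an integer. Let $n_0$ be the largest $2$-adic valuation of these integers. The isogenies can be twisted by any $\chi$. So the induced maps on the groups $\Sha[2^\infty]$ and $\Sha_{\rm nd}$ of the twists have kernels killed by $2^{n_0}$.

Apply Proposition \ref{count} with $n+n_0$ in place of $n$. For each character it provides, some $\Sha_{\rm nd}(k,(A')^\chi)$ contains $(\Z/2^{n+n_0})^r$. The image of this subgroup in $\Sha_{\rm nd}(k,A^\chi)$ has $(\Z/2^n)^r$ as a quotient, and therefore contains a copy of $G$. Since $C_2^{n+n_0} \le (C_2^{1+n_0})^n$, the density bound has the stated form. $\Box$

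\section{Connections with the expected distribution}

The moment bound also shows that the dependence on $r$ in Theorem \ref{main} has the correct order. Let $n_0$ be as in the proof above; we may take $n_0=0$ if $A[2]$ is irreducible.

\begin{proposition}\label{sharp} There is a constant $c>0$ such that, for all $n>n_0$ and $r \ge 1$, the characters $\chi$ for which $(\Z/2^n)^r$ embeds in $\Sha(k,A^\chi)$ have upper density $\ll \exp(-cr^2)$. \end{proposition}

{\em Proof:} For such a $\chi$ and any $A' \in \calA$, the image of $(\Z/2^n)^r$ in $\Sha(k,(A')^\chi)$ has $(\Z/2)^r$ as a quotient. So $\#\Sel^{(2)}(k,(A')^\chi) \ge 2^r$ for all $A' \in \calA$. By (\ref{minmoment}), the upper density is $\ll \exp(C_1\kappa^2)2^{-\kappa r}$ for every $\kappa \ge 1$. For $r \ge 4C_1$ take $\kappa=\lfloor r/(4C_1) \rfloor$; smaller $r$ are absorbed in the implied constant. $\Box$

\smallskip

Several things are not proved here. The conjecture of \cite{bkls} for orders with an odd prime factor is beyond the method, which rests on the congruence $\chi \equiv 1$ mod $2$. We do not expect the factor $C^n$ to be optimal, and we do not show that the densities exist; where the hypotheses of \cite{smith2}, Theorem 2.14 hold, that theorem is more precise. Unlike Kim and Yu \cite{kimyu}, we do not bound the ranks of our twists independently of $r$. Finally, in genus $2$ our elements of order $2$ give $2$-coverings of the twisted Jacobians that violate the Hasse principle, but we make no claim that the associated K3 surfaces violate it too, as they do in \cite{lvl} and \cite{corn}.

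\begin{thebibliography}{99}

\bibitem{bartelmorgan} A. Bartel and A. Morgan, {\em On $2$-Selmer distributions for abelian varieties with extra endomorphisms}, with an appendix by S. Frengley, arXiv:2612.02246.

\bibitem{bkls} M. Bhargava, Z. Klagsbrun, R. J. Lemke Oliver and A. Shnidman, {\em Elements of given order in Tate-Shafarevich groups of abelian varieties in quadratic twist families}, Algebra Number Theory {\bf 15} (2021); arXiv:1904.00116.

\bibitem{corn} P. Corn, {\em Tate-Shafarevich groups and K3 surfaces}, Math. Comp. {\bf 79} (2010); arXiv:0711.4436.

\bibitem{flynn} E. V. Flynn, {\em Arbitrarily large $2$-torsion in Tate-Shafarevich groups of abelian varieties}, Acta Arith. {\bf 191} (2019).

\bibitem{goldstein} L. J. Goldstein, {\em A generalization of the Siegel-Walfisz theorem}, Trans. Amer. Math. Soc. {\bf 149} (1970), 417--429.

\bibitem{kimyu} M. Kim and M. Yu, {\em Growth of Tate-Shafarevich groups under quadratic twists}, arXiv:2612.30264.

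\bibitem{koch} H. Koch, {\em Galois theory of $p$-extensions}, Springer, 2002.

\bibitem{lvl} A. Logan and R. van Luijk, {\em Nontrivial elements of Sha explained through K3 surfaces}, Math. Comp. {\bf 78} (2009); arXiv:0706.0541.

\bibitem{mitsui} T. Mitsui, {\em Generalized prime number theorem}, Jpn. J. Math. {\bf 26} (1956), 1--42.

\bibitem{morishita} M. Morishita, {\em Knots and primes}, Universitext, Springer, 2012.

\bibitem{nsw} J. Neukirch, A. Schmidt and K. Wingberg, {\em Cohomology of number fields}, second edition, Springer, 2008.

\bibitem{rademacher} H. Rademacher, {\em On the Phragm\'en-Lindel\"of theorem and some applications}, Math. Z. {\bf 72} (1959), 192--204.

\bibitem{smith1} A. Smith, {\em The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, J. Amer. Math. Soc. (2026); arXiv:2207.05674.

\bibitem{smith2} A. Smith, {\em The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, J. Amer. Math. Soc. (2026); arXiv:2207.05143.

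\bibitem{smith3} A. Smith, {\em The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\end{thebibliography}

\end{document}
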